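\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\bA}{\mathbf A}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Maximal estimates for rough curves]{Sharp maximal estimates for rough curves\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kappa$ be the product of the Frenet curvatures of a curve in $\R^n$.
We prove that the maximal function over dilates of the curve is bounded on
$L^p$ for $p>n+1/q$, with a norm controlled by the size of the curve, its
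total curvatures, and $\|1/\kappa\|_{L^q}$. The exponent is sharp for every
$0<q\le\infty$. Neither upper bounds nor moduli of continuity for the
curvatures enter, so the estimate extends to curves whose curvatures are
measures. The proof is self-contained and uses no decoupling theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. Consider a curve $\gamma\in C^n([0,\ell];\R^n)$, parametrized by
arclength, whose first $n$ derivatives are everywhere linearly independent.
Its Frenet frame satisfies
\begin{equation}\label{frenet}
 \gamma'=e_1,\qquad e_j'=-\kappa_{j-1}e_{j-1}+\kappa_je_{j+1}\quad(1\le j\le n),
\end{equation}
where $\kappa_0=\kappa_n=0$ and the curvatures $\kappa_1,\dots,\kappa_{n-1}$
are continuous and positive. For a Borel function $f$, put
\[
 M_\gamma f(x):=\sup_{t>0}\int|f(x-t\gamma(s))|\dd s,
\]
the integral being taken over the parameter interval.

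\begin{theorem}\label{thm:main}
Let $0<q\le\infty$ and $L\ge1$. Suppose that $\ell\le L$, $|\gamma|\le L$, and
\begin{equation}\label{hyp}
 \|\kappa_j\|_{L^1}\le L\quad(1\le j\le n-1),\qquad
 \|(\kappa_1\cdots\kappa_{n-1})^{-1}\|_{L^q}\le L.
\end{equation}
Then, for $n+1/q<p\le\infty$,
\begin{equation}\label{main}
 \|M_\gamma f\|_{L^p(\R^n)}\le C(n,p,q,L)\|f\|_{L^p(\R^n)}.
\end{equation}
The same estimate holds for every uniform limit of such curves.
\end{theorem}

To our knowledge, when $n\ge3$ this is new even for $q=\infty$ and a single
nondegenerate curve of class $C^n$. The limits in the theorem can be much
rougher. Prescribe any finite nonnegative measures as curvatures, subject only
to the second condition in \eqref{hyp} for their absolutely continuous parts.
By the inequalities of H\"older and Jensen, their periodic mollifications obey
\eqref{hyp} uniformly, and a subsequence of the solutions of \eqref{frenet}
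converges. Thus singular parts and dense sets of atoms are allowed in every
curvature. Here is an explicit special case.

\begin{corollary}\label{cor:graph}
Let $\phi\in C([0,1])$. Suppose that the distribution $\phi^{(n)}$ is a finite
nonnegative measure on $(0,1)$, and that the density $\omega$ of its
absolutely continuous part satisfies $1/\omega\in L^q$. If $\gamma$ is any
translate of $(s,s^2,\dots,s^{n-1},\phi(s))$, then $M_\gamma$ is bounded on
$L^p(\R^n)$ for $p>n+1/q$.
\end{corollary}

The exponent $n+1/q$ cannot be lowered. Take $\phi(s)=1+s^k$ with $k=n$ or
$n<k<n+1/q$, and let $f$ be the indicator of $\{|x|\le C,\ |x_n|\le\delta\}$.
The choice $t=x_n$ gives $M_\gamma f\gtrsim\delta^{1/k}$ on a set of measure
one, so boundedness forces $p\ge k$. The subarcs of this curve that omit $s=0$
satisfy \eqref{hyp} uniformly. We make no assertion at $p=n+1/q$.

The total curvatures cannot be omitted from \eqref{hyp}. The helices
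$(s,1+\delta^2\cos(s/\delta),\delta^2\sin(s/\delta))$ have
$\kappa_1,\kappa_2\gtrsim1$, but they converge to a segment whose maximal
operator is unbounded for all $p<\infty$.

\subsection{Previous results}

For smooth plane curves with nonvanishing curvature, the range $p>2$ is due to
Bourgain \cite{B}; another proof was given by Mockenhaupt--Seeger--Sogge
\cite{MSS}. Marletta \cite{M} studied maximal averages over plane curves with
a power of the curvature as a weight. The first bounds for smooth space curves
were obtained by Pramanik--Seeger \cite{PS}, who also passed to curves of
finite type by rescaling. In $\R^3$ the range $p>3$ was reached by Ko--Lee--Oh
\cite{KLO1} and Beltran--Guo--Hickman--Seeger \cite{BGHS}. After the
higher-dimensional results of Ko--Lee--Oh \cite{KLO2} and Gan--Maldague--Oh
\cite{GMO}, the range $p>n$ for smooth nondegenerate curves in $\R^n$ was
proved by Gan--Oh--Shin \cite{GOS}. Their theorem is the closest earlier
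result, and it is the smooth case of Theorem~\ref{thm:main} with $q=\infty$.

These works on space curves use more than $n$ derivatives, and they rely on
short arcs being close to the moment curve after an affine rescaling. Under
\eqref{hyp}, rescaled arcs may instead resemble polygons at arbitrarily small
scales. Low regularity has been treated in related planar problems.
Seeger--Ziesler \cite{SZ} proved Bochner--Riesz estimates for arbitrary convex
domains, and Pramanik--Yang--Zahl \cite{PYZ} extended Wolff's circular maximal
estimate to $C^2$ curves.

\subsection{Ingredients of the proof}

Following \cite{KLO1,GOS}, we regard the maximal inequality as an estimate
with respect to an $n$-dimensional measure in $\R^{n+1}$.

\subsubsection{Chebyshev systems}

After a change of frame, the coordinates of $\gamma$ form a complete Chebyshev
system, a classical notion for which we refer to \cite{KS}. We localize
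frequencies according to the sizes of the associated quasi-derivatives. For
smooth curves, decompositions by the sizes of derivatives appear in
\cite{GGW,GMO}. The parameter interval is divided by a stopping rule adapted
to the curvatures, as in \cite{SZ}.

\subsubsection{An orthogonality estimate at one scale}

Counting sign changes gives an $L^{2m}$ square function estimate when the
$m$-th quasi-derivative dominates. For $m=2$ this is the C\'ordoba--Fefferman
argument, and for smooth nondegenerate curves such estimates are due to
Gressman--Guo--Pierce--Roos--Yung \cite{GGPRY}. We iterate the estimate in the
manner of \cite{PS}, with a weight built from the functions themselves. The
outcome, Proposition~\ref{prop:multi}, is a substitute for the refined
decoupling of Guth--Iosevich--Ou--Wang \cite{GIOW}. It controls an oscillatory
integral wherever its positive majorant is not too large.

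\subsubsection{Absorbing the majorant}

In \cite{GOS}, refined decoupling is combined with a separate weighted estimate
for positive sums, proved by induction on the exponent. Here the majorant
belongs to the same class as the original integral. Its level set is therefore
governed by the constant we are estimating, and can be absorbed.

\subsection{Organization of the paper}

Section~\ref{sec:red} deduces Theorem~\ref{thm:main} and
Corollary~\ref{cor:graph} from a weighted inequality,
Theorem~\ref{thm:weighted}. Section~\ref{sec:prelim} contains elementary
lemmas. The multiscale estimate is proved in Section~\ref{sec:multi}, and the
weighted inequality in Section~\ref{sec:final}.

\subsection{Notations}

We write $w(I)=\int_Iw$ and $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\dd x$.
Families $(F_s)$ are jointly measurable. Implicit constants may depend on
$n,p,q,L$ and on the exponents $r,\eta$ introduced below. In
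Section~\ref{sec:multi} they depend only on $n$ unless indicated otherwise.

\section{Reduction to a weighted estimate}\label{sec:red}

\subsection{Reduction to admissible arcs}

\begin{definition}\label{def:arc}
An arc $\gamma:I_0\to\R^n$ on a compact interval is \emph{admissible} if there
are $C^1$ maps $\gamma_0=\gamma,\gamma_1,\dots,\gamma_n$ and positive
continuous functions $w_1\equiv1,w_2,\dots,w_n$ such that
\[
 \gamma_{j-1}'=w_j\gamma_j,\quad w_j(I_0)\le1\quad(1\le j\le n),\qquad
 \gamma_n'=0,\qquad \|(w_2\cdots w_n)^{-1}\|_{L^q(I_0)}\le L,
\]
and such that $\gamma$, the matrix $(\gamma_1,\dots,\gamma_n)$, and its inverse
are bounded by $L$.
\end{definition}

\begin{lemma}\label{lem:arc}
To prove Theorem~\ref{thm:main} and Corollary~\ref{cor:graph}, it suffices to
prove \eqref{main} for admissible arcs, $p<\infty$, and $0\le f\in C_c^\infty$.
\end{lemma}

\begin{proof}
The case $p=\infty$ is trivial. For $0\le f\in C_c^\infty$, the estimate
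passes to uniform limits of curves by Fatou's lemma. It extends to nonnegative
lower semicontinuous functions by monotone convergence. It then holds for
Borel $f$, since $|f|$ has a lower semicontinuous majorant of nearly the same
norm.

Let $\gamma$ satisfy \eqref{hyp}. Cut it into $O(1)$ arcs whose lengths and
total curvatures are at most a small constant $c_n$. On each arc, after an
orthogonal change of variables, the frame $O=(e_1,\dots,e_n)$ is close to the
identity. Factor it as $O=XU$, where $X$ is lower triangular with unit
diagonal and $U$ is upper triangular with diagonal entries $u_j$. Both factors
are $C^1$ and close to the identity. Write \eqref{frenet} as $O'=OK$. Then
\[
 X^{-1}X'=UKU^{-1}-U'U^{-1}.
\]
The left side is strictly lower triangular. The right side vanishes below the
subdiagonal, and its $(j+1,j)$ entry is $\kappa_ju_{j+1}/u_j$. So the columns
$\gamma_j$ of $X$ satisfy
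\[
 \gamma'=u_1\gamma_1,\qquad
 \gamma_j'=\frac{u_{j+1}}{u_j}\kappa_j\gamma_{j+1}\quad(j<n),\qquad\gamma_n'=0.
\]
With a primitive of $u_1$ as the parameter, the arc is admissible for a larger
value of $L$. This changes $\mathrm ds$ by a factor comparable to one.

For Corollary~\ref{cor:graph}, mollify $\phi$ on a compact subinterval of
$(0,1)$. For the mollified curve take $\gamma_j=\gamma^{(j)}$ and $w_j=1$ when
$j<n$, and take $\gamma_n=(0,\dots,0,1)$ and $w_n=\phi^{(n)}$. The frame, its
inverse, and $\int w_n$ are uniformly bounded, and Jensen's inequality gives
$\|1/w_n\|_q\le\|1/\omega\|_q$. Hence the curve consists of $O(1)$ admissible
arcs. Now remove the mollification and exhaust $(0,1)$.
\end{proof}

\subsection{The weighted estimate}

From now on $\gamma$ is an admissible arc and $r>n+1/q$ is fixed. Put
$\Gamma_0=(\gamma,1)$ and $\Gamma_j=(\gamma_j,0)$ for $1\le j\le n$. These
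vectors form a uniformly bounded basis of $\R^{n+1}$ with uniformly bounded
dual basis. For $\zeta=(\xi,\tau)$, the \emph{quasi-derivatives}
$P_j(s)=P_j(s;\zeta):=\zeta\cdot\Gamma_j(s)$ satisfy
\begin{equation}\label{system}
 P_{j-1}'=w_jP_j\quad(1\le j\le n),\qquad P_n'=0.
\end{equation}
For $\lambda\ge2$, let $\mathcal F_\lambda$ be the class of families
$(F_s)_{s\in I_0}$ of functions on $\R^{n+1}$ such that
$\int\|F_s\|_2^2\dd s<\infty$ and
\[
 \|F_s\|_\infty\le1,\qquad
 \supp\widehat F_s\subset\{\zeta:|P_0(s)|\le1,\ |P_j(s)|\le\lambda
 \text{ for }1\le j\le n\}.
\]
Throughout, $\nu$ is a Borel measure on $\R^{n+1}$ with
\begin{equation}\label{growth}
 \nu(B(z,\rho))\le\rho^n\qquad(z\in\R^{n+1},\ \rho>0).
\end{equation}

\begin{theorem}\label{thm:weighted}
For all $\eta>0$, $\alpha>0$, and $(F_s)\in\mathcal F_\lambda$,
\[
 \nu\Big\{\Big|\int_{I_0}F_s\dd s\Big|>\alpha\Big\}
 \lesssim\lambda^\eta\alpha^{-r-1}\int_{I_0}\|F_s\|_2^2\dd s.
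\]
\end{theorem}

We also need two lemmas, which are proved in Section~\ref{sec:prelim}.

\begin{lemma}\label{lem:sublevel}
For $\xi\ne0$, the interval $I_0$ is a union of at most $n-1$ intervals on
which $P_1=\xi\cdot\gamma'$ is monotone. Moreover, for $\delta>0$,
\[
 |\{s\in I_0:|P_1(s)|\le\delta|\xi|\}|\lesssim\delta^{1/(r-1)}.
\]
\end{lemma}

\begin{lemma}\label{lem:trace}
Let $F\in L^2(\R^{n+1})$ have Fourier support in $B(0,R)$. Let $V>0$ satisfy
$V(z+u)\le(1+R|u|)^NV(z)$ for all $z,u$. Then, for $k\ge1$,
\[
 \int|F|^kV\dd\nu\le C_{n,k,N}\,R\int|F|^kV\dd z.
\]
\end{lemma}

\begin{proposition}
Theorem~\ref{thm:weighted} implies Theorem~\ref{thm:main} and
Corollary~\ref{cor:graph}.
\end{proposition}

\begin{proof}
Given $n+1/q<p<\infty$, choose $r>n+1/q$ with $r<p<r+1$. Put
$A_tf(x)=\int_{I_0}f(x-t\gamma(s))\dd s$. We claim that, for some $c>0$,
\begin{equation}\label{local}
 \Big\|\sup_{1\le t\le2}|A_tf|\Big\|_p\lesssim\lambda^{-c}\|f\|_p
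 \qquad\text{if }\supp\widehat f\subset\{\lambda/2\le|\xi|\le2\lambda\}.
\end{equation}

\noindent\textbf{Step 1. Splitting the average.}
Let $\Pi_\lambda$ be a smooth cutoff to $|\xi|\sim\lambda$ that equals one on
this annulus. Fix a Borel function $t(x)\in[1,2]$ and put
$Tf(x)=A_{t(x)}\Pi_\lambda f(x)$. A constant multiple $\nu$ of the image of
Lebesgue measure under $x\mapsto(x,t(x))$ satisfies \eqref{growth}. Choose a
Schwartz function $b$ with $b(0)=0$, $|b|\ge1$ on $[1,2]$, and
$\supp\widehat b\subset[-1,1]$. Choose $\beta\in C_c^\infty((-2,2))$ equal to
one on $[-1,1]$.

Let $|E|<\infty$, $f=\Pi_\lambda1_E$, $0<\theta\le1$, and
$D=\lambda\theta^{r-1}$. Define
\[
 \widehat f_s(\xi)=\beta(\xi\cdot\gamma'(s)/D)\widehat f(\xi),\qquad
 F_s(x,t)=b(t)f_s(x-t\gamma(s)),
\]
and write $b(t)A_tf(x)=G_1+G_2$ with $G_1=\int F_s\dd s$. We have
$\widehat F_s(\zeta)=\widehat f_s(\xi)\widehat b(P_0(s))$ and
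$\|F_s\|_\infty\lesssim1$. Hence a constant multiple of $(F_s)$ belongs to
$\mathcal F_{C\lambda}$, and $G_1,G_2$ have Fourier support in $B(0,C\lambda)$.
By Plancherel's theorem in $x$ and Lemma~\ref{lem:sublevel},
\[
 \int\|F_s\|_2^2\dd s\lesssim\theta|E|,\qquad\|G_1\|_2^2\lesssim\theta^2|E|.
\]
The function $u\mapsto(1-\beta(u/D))/u$ has supremum and total variation
$O(1/D)$. Since $P_1$ is piecewise monotone, one integration by parts gives
\[
 \Big|\int_{I_0}e^{-it\xi\cdot\gamma(s)}\big(1-\beta(P_1(s)/D)\big)\dd s\Big|
 \lesssim\frac1{|t|D}.
\]
As $b(t)/t\in L^2$, it follows that $\|G_2\|_2^2\lesssim D^{-2}|E|$.
Theorem~\ref{thm:weighted} and Lemma~\ref{lem:trace} now yield
\begin{equation}\label{split}
 |\{|T1_E|>\alpha\}|\lesssim
 \Big(\min\{\lambda^\eta\theta\alpha^{-r-1},\ \lambda\theta^2\alpha^{-2}\}
 +\lambda^{-1}\theta^{2-2r}\alpha^{-2}\Big)|E|.
\end{equation}

\noindent\textbf{Step 2. Interpolation.}
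Since $|T1_E|\lesssim1$, it suffices to consider $\alpha\le1$. If
$\alpha\ge\lambda^{-1/r}$, take $\theta=\alpha$ and use the first entry of the
minimum. Otherwise take $\theta=\lambda^{-1/r}$ and use the second. In both
cases,
\[
 |\{|T1_E|>\alpha\}|\lesssim\lambda^\eta\alpha^{-r}|E|.
\]
Taking instead $\theta=\lambda^{-1/(4r)}$ and $\eta$ small in \eqref{split}
gives
\[
 |\{|T1_E|>\alpha\}|\lesssim\lambda^{-1/(5r)}\alpha^{-r-1}|E|.
\]
Marcinkiewicz interpolation between these restricted weak type bounds
\cite[Chapter~V]{SW} gives $\|T\|_{p\to p}\lesssim\lambda^{-c}$ when $\eta$ is
small enough. The bound is uniform in $t(x)$, so \eqref{local} follows.

\smallskip
\noindent\textbf{Step 3. All dilations.}
For each $j\in\mathbb Z$, write $f=f_{\le-j}+\sum_{k\ge1}f_{k-j}$, where $f_l$
is the Littlewood--Paley piece at frequency $2^l$. For $2^j\le t\le2^{j+1}$,
the function $|A_tf_{\le-j}|$ is bounded by a constant times the
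Hardy--Littlewood maximal function of $f$. By scaling, \eqref{local}, and
$p\ge2$,
\[
 \Big\|\sup_j\sup_{2^j\le t\le2^{j+1}}|A_tf_{k-j}|\Big\|_p^p
 \lesssim2^{-ckp}\sum_l\|f_l\|_p^p\lesssim2^{-ckp}\|f\|_p^p.
\]
Sum the norms over $k$ and apply Lemma~\ref{lem:arc}.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Chebyshev systems}

Let $k\ge0$, and let $v_1,\dots,v_k$ be positive and continuous on a compact
interval $I$. With a fixed choice of sign, consider the system
\begin{equation}\label{cheb}
 Q_{j-1}'=\pm v_jQ_j\quad(1\le j\le k),\qquad Q_k'=0.
\end{equation}

\begin{lemma}\label{lem:zeros}
For a nonzero solution of \eqref{cheb}, the function $Q_0$ has at most $k$
zeros. Given $l\le k$ distinct interior points of $I$, there is a solution
for which $Q_0$ vanishes exactly at these points and changes sign at each.
\end{lemma}

\begin{proof}
Let $Q_{l'}$ be the last component that is not identically zero. It is a
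nonzero constant, so by Rolle's theorem $Q_j$ has at most $l'-j$ zeros for
$j\le l'$. This proves the first assertion.

The solutions with $Q_j=0$ for $j>l$ form a space of dimension $l+1$, so some
nonzero one has $Q_0=0$ at the given points. Then $l'=l$ and $Q_0$ has no
other zeros. If $l\ge1$, the $l-1$ zeros of $Q_1$ supplied by Rolle's theorem
are all its zeros. Hence $Q_0'\ne0$ at the given points.
\end{proof}

\begin{lemma}\label{lem:small}
Assume $v_j(I)\le1$ for all $j$. Let $J_1,\dots,J_N\subset I$ be adjacent
intervals, where $N=2^{k+1}-1$, such that $v_j(J_i)\ge h_j>0$ for all $i,j$.
If a solution of \eqref{cheb} satisfies $|Q_0|\le\sigma$ somewhere in each
$J_i$, then
\[
 \max_j\sup_I|Q_j|\le C_k\,\sigma/(h_1\cdots h_k).
\]
\end{lemma}

\begin{proof}
We show by induction on $j$ that every block of $2^{j+1}-1$ adjacent intervals
contains a point where $|Q_j|\le\sigma_j:=2^j\sigma/(h_1\cdots h_j)$. For
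$j\ge1$, the block consists of two blocks of the preceding size and one
interval between them. Choose points $u<u'$ in these two blocks where
$|Q_{j-1}|\le\sigma_{j-1}$. Then $|\int_u^{u'}Q_jv_j|\le2\sigma_{j-1}$ and
$\int_u^{u'}v_j\ge h_j$, and the mean value theorem completes the induction.

Since $h_j\le1$, we have $\sigma_j\le\sigma_k$. Now $Q_k$ is constant, and
$\sup|Q_{j-1}|\le\sigma_k+\sup|Q_j|$ by \eqref{cheb}. The lemma follows.
\end{proof}

\subsection{Level sets of the curvatures}

Call a measurable set $S\subset I_0$ a \emph{$B$-set} if there are positive
numbers $B_1,\dots,B_n$ with product $B$ such that $w_j\ge B_j$ on $S$. For
such a set and every interval $J\subset I_0$,
\begin{equation}\label{Bset}
 |J\cap S|\le w_j(J)/B_j\qquad(1\le j\le n).
\end{equation}

\begin{lemma}\label{lem:classes}
Let $0<\alpha\le1/2$. Apart from a set of measure at most $\alpha$, the
interval $I_0$ is a disjoint union of $O(\log^{n-1}(1/\alpha))$ sets, each of
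which is a $B$-set with $B_1=1$ and $B\gtrsim\alpha^{1/q}$.
\end{lemma}

\begin{proof}
Discard the points where $w_2\cdots w_n<L^{-1}(\alpha/2)^{1/q}$ or some $w_j$
exceeds $2n/\alpha$. By Chebyshev's inequality they have measure at most
$\alpha$. At the other points $\alpha^{n+1/q}\lesssim w_j\lesssim\alpha^{-1}$.
Sort these points by the dyadic sizes of $w_2,\dots,w_n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sublevel}]
By \eqref{system} and Lemma~\ref{lem:zeros}, $P_2$ vanishes identically or has
at most $n-2$ zeros. This gives the monotonicity, and shows that the sublevel
set is a union of at most $n-1$ intervals.

Let $J$ be one of them, of length $d>0$. Lemma~\ref{lem:classes} with
$\alpha=d/2$ provides a $B$-set $S$ with $B\gtrsim d^{1/q}$ and
$|J\cap S|\gtrsim d\log^{1-n}(2/d)$. Divide $J$ into $2^n-1$ intervals $J_i$
that meet $S$ in sets of equal measure, so that
$w_j(J_i)\gtrsim B_j|J\cap S|$. Apply Lemma~\ref{lem:small} to
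$P_1,\dots,P_n$. Since $\max_{j\ge1}|P_j|\sim|\xi|$, we obtain
$B|J\cap S|^{n-1}\lesssim\delta$. As $r>n+1/q$, this implies
$d^{r-1}\lesssim\delta$.
\end{proof}

\subsection{Local constancy}

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
Write $F=F*\varphi_R$, where $\varphi_R=R^{n+1}\varphi(R\,\cdot)$ and
$\varphi$ is a fixed Schwartz function. By H\"older's inequality,
\[
 |F(z)|^kV(z)\lesssim\int|F(z')|^kV(z')\,
 |\varphi_R(z-z')|(1+R|z-z'|)^N\dd z'.
\]
Integrate in $z$ against $\nu$. By \eqref{growth}, the last two factors
contribute $O(R)$.
\end{proof}

\section{The multiscale estimate}\label{sec:multi}

Let $0<\ep\le1/6$ and $\bA=(A_1,\dots,A_n)\in\R^n$. Set $A_0=0$ and
\[
 a_j=1+|A_j|,\qquad b_j=1+\ep|A_j|\qquad(0\le j\le n),\qquad a=\max_ja_j.
\]
The \emph{plank of type $\bA$ at $s$} is
\[
 \Omega_s:=\{\zeta:|P_j(s;\zeta)-A_j|\le b_j\text{ for }0\le j\le n\}.
\]
Convolving $(1+|y|)^{-n-2}$ with a suitable nonnegative Schwartz function, we
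obtain a probability density $\Phi$ on $\R^{n+1}$ such that
\begin{equation}\label{Phi}
 \begin{gathered}
 \supp\widehat\Phi\subset[-1,1]^{n+1},\qquad\Phi(y)\sim(1+|y|)^{-n-2},\\
 \Phi(y+y')\le(1+|y'|)^{n+2}\Phi(y).
 \end{gathered}
\end{equation}
Let $\Phi_s$ be the density of the image of $\Phi\dd y$ under
$T_sy=\sum_{j=0}^ny_jb_j^{-1}\Gamma_j(s)$. Its Fourier transform is supported
where $|P_j(s)|\le b_j$ for all $j$.

Fix a $B$-set $S$ and functions $F_s$ with $\supp\widehat F_s\subset\Omega_s$
and $\int_S\|F_s\|_2^2\dd s<\infty$. For an interval $I\subset I_0$, put
\begin{equation}\label{majorant}
 g_s=|F_s|^2*\Phi_s,\qquad F_I=\int_{I\cap S}F_s\dd s,\qquad
 g_I=\int_{I\cap S}g_s\dd s.
\end{equation}
The function $F_s$ is reproduced by convolution with a kernel bounded by
$C\Phi_s$. Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{CS}
 |F_I|^2\lesssim|I\cap S|\,g_I.
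\end{equation}
The function $g_I$ is bounded and integrable. It is positive everywhere unless
$g_I=F_I=0$, and intervals of the latter kind will be ignored. Define
\[
 \E_k(I):=\int_{\R^{n+1}}|F_I|^{2k}g_I^{1-k}\qquad(0\le k\le n).
\]
Thus $\E_0(I)=\int_{I\cap S}\|F_s\|_2^2\dd s$. By \eqref{CS} and \eqref{Bset},
\begin{equation}\label{drop}
 \E_k(I)\lesssim\frac{w_k(I)}{B_k}\,\E_{k-1}(I)\qquad(1\le k\le n).
\end{equation}

\begin{proposition}\label{prop:multi}
For every $\eta>0$ there is $\ep=\ep(n,\eta)$ such that
\[
 \E_n(I_0)\le C_{n,\eta}\,a^{\eta-1}B^{-1}\E_0(I_0).
\]
\end{proposition}

We take $\ep=c_n\delta^n$, where $c_n$ is the small constant required in
Lemma~\ref{lem:step} and $\delta=\delta(n,\eta)\in(0,1)$ is chosen at the end.
Put
\[
 W_j(I)=w_1(I)\cdots w_j(I),\qquad\Lambda_j(I)=a_jW_j(I)\qquad(0\le j\le n).
\]
Then $W_j\le1$ and $\Lambda_0=1$. The \emph{level} of $I$ is the least index
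$m$ maximizing $\Lambda_m(I)$. For $i<j$, the ratio $\Lambda_j/\Lambda_i$ does
not increase on passing to a subinterval. Hence neither does the level. An
interval of level $m\ge1$ is \emph{regular} if
\begin{equation}\label{regular}
 \Lambda_j(I)\le\ep\Lambda_m(I)\qquad\text{for all }j\ne m.
\end{equation}

\subsection{The estimate at one scale}

Let $I$ be regular of level $m$, and put $v_j=w_j/w_j(I)$. Divide $I$ from left
to right into closed intervals $J$, its \emph{children}, ending each one when
\begin{equation}\label{stop}
 \min_{1\le j\le m}v_j(J)=\delta.
\end{equation}
For the last child the minimum may be smaller.

\begin{lemma}\label{lem:step}
With the sum taken over the children of $I$,
\[
 \E_m(I)\lesssim\int\Big(\sum_J|F_J|^2\Big)^mg_I^{1-m}.
\]
\end{lemma}

\begin{proof}
We omit the argument $I$ from $W_j$ and $\Lambda_j$. Let $s_I$ be the left
endpoint of $I$.

\smallskip
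\noindent\textbf{Step 1. Normalization.}
Put $p_j=W_jP_j/\Lambda_m$, so that $p_{j-1}'=v_jp_j$ and $p_n'=0$. By
\eqref{regular} with $j=0$, we have $a_m\ge\Lambda_m\ge1/\ep$. Let $s\in I$
and $\zeta\in\Omega_s$. Since $|P_j(s)|\le2a_j$,
\begin{equation}\label{norm1}
 |p_j(s)|\le2\ep\quad(j\ne m),\qquad p_m(s)=\operatorname{sgn}A_m+O(\ep).
\end{equation}
Integrating the equations for $p_n,\dots,p_m$ in turn and using $v_j(I)=1$
gives
\begin{equation}\label{norm2}
 p_m(u)=\operatorname{sgn}A_m+O(\ep)\qquad\text{for all }u\in I.
\end{equation}

\noindent\textbf{Step 2. Smoothing the weight.}
For $y\in\R^m$, set
\[
 Uy=\sum_{j=0}^{m-1}y_j\frac{W_j}{\ep\Lambda_m}\Gamma_j(s_I).
\]
Iterated integration of $\Gamma_{j-1}'=w_j\Gamma_j$ shows that, for $s\in I$,
$\Gamma_j(s_I)=\sum_{i\ge j}c_{ji}\Gamma_i(s)$ with $|c_{ji}|\le W_i/W_j$.
Also $b_iW_i\le1+\ep\Lambda_i\le2\ep\Lambda_m$. Therefore
$|T_s^{-1}Uy|\lesssim|y|$, and \eqref{Phi} gives
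$g_I(z\pm Uy)\lesssim(1+|y|)^{n+2}g_I(z)$.

Fix a Schwartz probability density $\varphi$ on $\R^m$ with
$\supp\widehat\varphi\subset[-1,1]^m$. Then
\begin{equation}\label{V}
 V(z):=\int g_I(z+Uy)^{1-m}\varphi(y)\dd y\sim g_I(z)^{1-m}.
\end{equation}
Expand $\int|F_I|^{2m}V$ as a sum of terms $\int HV$, where
\[
 H=F_{J_1}\cdots F_{J_m}\overline{F_{J_1'}}\cdots\overline{F_{J_m'}}.
\]
These converge absolutely, because $|H|V\lesssim g_I$ by \eqref{CS}. If
$\int HV\ne0$, then $\int H(\cdot-Uy)\varphi(y)\dd y$ is not identically zero,
by Fubini's theorem. Its Fourier transform is
$\widehat H(\zeta)\widehat\varphi(U^T\zeta)$. Consequently there are
$s_i\in J_i$, $s_i'\in J_i'$, $\zeta_i\in\Omega_{s_i}$, and
$\zeta_i'\in\Omega_{s_i'}$ such that
\begin{equation}\label{relation}
 \Big|p_j\Big(s_I;\ \sum_{i=1}^m(\zeta_i-\zeta_i')\Big)\Big|\le\ep
 \qquad(0\le j<m).
\end{equation}

\noindent\textbf{Step 3. Counting sign changes.}
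Reorder each $m$-tuple so that both the children and the points are
nondecreasing. We claim that, for each $i$, fewer than $2^m-1$ children lie
strictly between $J_i$ and $J_i'$.

Consider the step function
\[
 \sigma(u)=\#\{i:s_i\ge u\}-\#\{i:s_i'\ge u\}.
\]
It is integer valued and compactly supported, and its total variation is at
most $2m$. So it has at most $m-1$ sign changes. Because of the ordering,
$|\sigma|\ge1$ strictly between $s_i$ and $s_i'$. By Lemma~\ref{lem:zeros},
the system
\[
 Q_{j-1}'=-v_{m-j}Q_j\quad(1\le j<m),\qquad Q_{m-1}'=0
\]
has a solution with $\sigma Q_0\ge0$ almost everywhere and
$\max_j\sup_I|Q_j|=1$. For every $\zeta$, the product rule gives
\[
 \frac{\mathrm d}{\mathrm du}\sum_{j=0}^{m-1}Q_jp_{m-1-j}=Q_0p_mv_m.
\]
If $\zeta\in\Omega_s$, we integrate from $s_I$ to $s$ and use \eqref{norm1}
and \eqref{norm2} to find
\[
 \sum_{j=0}^{m-1}Q_j(s_I)\,p_{m-1-j}(s_I;\zeta)
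 =-\operatorname{sgn}A_m\int_{s_I}^sQ_0v_m+O(\ep).
\]
The left side is linear in $\zeta$. Add this identity over the $\zeta_i$ and
subtract it over the $\zeta_i'$. By \eqref{relation},
\[
 \int_I|\sigma|\,|Q_0|\,v_m=\int_I\sigma Q_0v_m\lesssim\ep.
\]
Suppose that $2^m-1$ children lie strictly between $J_i$ and $J_i'$. Each
satisfies \eqref{stop}, and so contains a point where
$|Q_0|\lesssim\ep/\delta$. Lemma~\ref{lem:small} then gives
$1\lesssim\ep\delta^{-m}\le c_n$. This is false when $c_n$ is small, and the
claim follows.

Thus each tuple $(J_i)$ gives a nonzero term with only $O(1)$ tuples $(J_i')$,
and conversely. Since $2|H|\le\prod_i|F_{J_i}|^2+\prod_i|F_{J_i'}|^2$, we obtain
\[
 \int|F_I|^{2m}V\lesssim\int\Big(\sum_J|F_J|^2\Big)^mV.
\]
In view of \eqref{V}, this proves the lemma.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Proposition~\ref{prop:multi}]
We build a tree of intervals with root $I_0$. An interval of level zero is a
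leaf. A regular interval has the children defined above. Any other interval
$I$ is \emph{transitional}. We divide it into $O(\ep^{-2})$ children $J$ with
$w_j(J)\le\ep^2w_j(I)$ for all $j$.

We first count the intervals on a branch. If $J$ is a child of a regular
interval $I$, then \eqref{regular}, \eqref{stop}, and $\ep\le\delta$ give
\[
 \max_j\Lambda_j(J)\le\delta\max_j\Lambda_j(I).
\]
This maximum lies in $[1,a]$ and does not increase along the branch. Hence a
branch has at most $\log a/\log(1/\delta)$ regular intervals. If $I$ is
transitional, then $\ep<\Lambda_j(I)/\Lambda_i(I)<1/\ep$ for some pair $i<j$.
On all descendants of $I$ this ratio is less than $\ep$, so the pair cannot
occur again. Hence a branch has at most $(n+1)^2$ transitional intervals. In
particular, the tree is finite.

Let $I$ have level $m\ge1$. Since $g_I=\sum_Jg_J$, H\"older's inequality gives
\[
 \Big(\sum_J|F_J|^2\Big)^mg_I^{1-m}\le\sum_J|F_J|^{2m}g_J^{1-m}.
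\]
Combine this with Lemma~\ref{lem:step} if $I$ is regular, and with the
Cauchy--Schwarz inequality if $I$ is transitional. We get
\begin{equation}\label{recursion}
 \E_m(I)\le C(I)\sum_J\E_m(J),
\end{equation}
where $C(I)\lesssim1$ in the first case and $C(I)\lesssim\ep^{-2n}$ in the
second.

For an interval $I$ of level $m$, define
$\mathcal D(I)=a_mB_1\cdots B_m\,\E_m(I)$. On a leaf, $\mathcal D=\E_0$. If a
child $J$ of $I$ has level $m'\le m$, then $\Lambda_m(J)\le\Lambda_{m'}(J)$.
So \eqref{drop} gives
\[
 a_mB_1\cdots B_m\,\E_m(J)
 \lesssim a_m\frac{W_m(J)}{W_{m'}(J)}B_1\cdots B_{m'}\,\E_{m'}(J)
 \le\mathcal D(J).
\]
By \eqref{recursion}, $\mathcal D(I)\lesssim C(I)\sum_J\mathcal D(J)$. Iterate
down to the leaves and use the additivity of $\E_0$. For some $C_1=C_1(n)$,
\[
 \mathcal D(I_0)\le C_{n,\ep}\,C_1^{\log a/\log(1/\delta)}\,\E_0(I_0)
 \le C_{n,\ep}\,a^\eta\,\E_0(I_0),
\]
where the last step holds once $\delta$ is chosen with $C_1\le\delta^{-\eta}$.

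Finally, let $m$ be the level of $I_0$. For every $j$ we have
$a_jW_n(I_0)\le\Lambda_j(I_0)\le a_mW_m(I_0)$, so
$W_n(I_0)/W_m(I_0)\le a_m/a$. Another use of \eqref{drop} gives
$\E_n(I_0)\lesssim(aB)^{-1}\mathcal D(I_0)$, which completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:weighted}}\label{sec:final}

We first treat a single $B$-set.

\begin{proposition}\label{prop:Bset}
Let $S$ be a $B$-set. For all $\eta>0$, $\alpha>0$, and
$(F_s)\in\mathcal F_\lambda$,
\begin{equation}\label{K}
 \nu\Big\{\Big|\int_SF_s\dd s\Big|>\alpha\Big\}
 \le K\alpha^{-n-1}\int_S\|F_s\|_2^2\dd s,
\end{equation}
where $K\lesssim\lambda^\eta B^{-1}$.
\end{proposition}

\begin{proof}
Fix $\gamma,S,\nu,\lambda$, and let $K$ be the least constant for which
\eqref{K} holds for all $\alpha$ and all families in $\mathcal F_\lambda$. The
level set is empty when $\alpha\ge1$. Thus Lemma~\ref{lem:trace}, with $k=2$
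and $V=1$, shows that $K\lesssim\lambda$. In particular, $K$ is finite.

Fix a family and write $\Sigma=\int_S\|F_s\|_2^2\dd s$. Let $\ep$ be given by
Proposition~\ref{prop:multi} with $\eta/2$ in place of $\eta$.

\smallskip
\noindent\textbf{Step 1. Decomposition into types.}
Choose a smooth partition of unity $(\psi_A)$ on $[-\lambda,\lambda]$, indexed
by $O_\ep(\log\lambda)$ numbers $A\in[-\lambda,\lambda]$, such that
\[
 0\le\psi_A\le1,\qquad\supp\psi_A\subset\{u:|u-A|\le1+\ep|A|\},\qquad
 \|\psi_A^\vee\|_1\lesssim1.
\]
For each $n$-tuple $\bA$ of indices, define
\[
 \widehat F_{s,\bA}(\zeta)=\widehat F_s(\zeta)\prod_{j=1}^n\psi_{A_j}(P_j(s;\zeta)).
\]
There are $N\lesssim(\log\lambda)^n$ types, and $F_s=\sum_\bA F_{s,\bA}$. Each
piece has Fourier support in the plank of type $\bA$ at $s$. Moreover,
$\|F_{s,\bA}\|_2\le\|F_s\|_2$ and $\|F_{s,\bA}\|_\infty^2\le C_0$ for some
$C_0\ge1$ depending only on $n$ and $\ep$. Let $g_{s,\bA}$ be the majorant in
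\eqref{majorant}, and put
\[
 F_\bA=\int_SF_{s,\bA}\dd s,\qquad g_\bA=\int_Sg_{s,\bA}\dd s.
\]
The level set in \eqref{K} is contained in $\bigcup_\bA(X_\bA\cup Y_\bA)$, where
\[
 X_\bA=\{g_\bA>2NC_0\alpha\},\qquad
 Y_\bA=\{|F_\bA|>\alpha/N,\ g_\bA\le2NC_0\alpha\}.
\]

\noindent\textbf{Step 2. Large majorants.}
We have $0\le g_{s,\bA}\le C_0$. On the Fourier support of $g_{s,\bA}$,
$|P_0(s)|\le1$ and $|P_j(s)|\le1+\ep\lambda\le\lambda$ for $j\ge1$. Hence
$(g_{s,\bA}/C_0)$ belongs to $\mathcal F_\lambda$. Also
\[
 \|g_{s,\bA}/C_0\|_2^2\le\|g_{s,\bA}\|_1\le\|F_s\|_2^2.
\]
The definition of $K$ therefore gives
\begin{equation}\label{X}
 \sum_\bA\nu(X_\bA)\le NK(2N\alpha)^{-n-1}\Sigma\le\tfrac12K\alpha^{-n-1}\Sigma.
\end{equation}

\noindent\textbf{Step 3. Small majorants.}
Let $a=1+\max_j|A_j|\le2\lambda$. The Fourier support of $F_\bA$ lies in
$B(0,Ca)$. Since $|T_s^{-1}u|\le Ca|u|$, property \eqref{Phi} allows us to
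apply Lemma~\ref{lem:trace} with $R=Ca$ and $V=g_\bA^{1-n}$. Together with
Proposition~\ref{prop:multi}, this gives
\[
 \int|F_\bA|^{2n}g_\bA^{1-n}\dd\nu
 \lesssim a\int|F_\bA|^{2n}g_\bA^{1-n}\dd z
 \lesssim\lambda^{\eta/2}B^{-1}\Sigma.
\]
On $Y_\bA$ the integrand is at least a constant times $N^{1-3n}\alpha^{n+1}$.
Thus
\begin{equation}\label{Y}
 \sum_\bA\nu(Y_\bA)\lesssim N^{3n}\lambda^{\eta/2}B^{-1}\alpha^{-n-1}\Sigma
 \lesssim\lambda^\eta B^{-1}\alpha^{-n-1}\Sigma.
\end{equation}
By \eqref{X} and \eqref{Y}, $K\le K/2+C\lambda^\eta B^{-1}$. Since $K$ is
finite, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
As $|I_0|\le1$, we may assume $\alpha<1$. Apply Lemma~\ref{lem:classes} with
$\alpha/2$. The discarded set contributes at most $\alpha/2$ to
$|\int F_s\dd s|$. The rest of $I_0$ consists of
$N'\lesssim\log^{n-1}(2/\alpha)$ disjoint $B$-sets with
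$B\gtrsim\alpha^{1/q}$. Applying Proposition~\ref{prop:Bset} to each of them at
height $\alpha/(2N')$, we obtain
\[
 \nu\Big\{\Big|\int_{I_0}F_s\dd s\Big|>\alpha\Big\}
 \lesssim\lambda^\eta(N')^{n+1}\alpha^{-n-1-1/q}\int_{I_0}\|F_s\|_2^2\dd s.
\]
Because $r>n+1/q$, we have $(N')^{n+1}\alpha^{-n-1-1/q}\lesssim\alpha^{-r-1}$.
This proves Theorem~\ref{thm:weighted}, and with it Theorem~\ref{thm:main} and
Corollary~\ref{cor:graph}.
\end{proof}

\end{document}
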